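# Volume-minimizing Schubert cycles and Lê's conjecture on sub-Grassmannians

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the least volume in every homology class of every quaternionic Grassmannian, with coefficients in ℤ or ℤ_m: it is attained by the corresponding sum of Schubert varieties. In particular, Lê's conjecture that all sub-Grassmannians minimize volume mod 2 holds over ℍ. Over ℝ and ℂ we prove the conjecture, in every ambient Grassmannian, for all types (p,q) outside a band of bounded width around p = q.

## 1. Introduction

Let 𝔽 be ℝ, ℂ or ℍ, and let $d=\dim_{\mathbb R}\mathbb F$. Let $G_{P,Q}$ be the Grassmannian of $Q$-planes in $\mathbb F^{P+Q}$, with its standard metric. For $1\le p\le P$ and $1\le q\le Q$, a *sub-Grassmannian* is a submanifold
$$G_{p,q}=\{W:\ U\subset W\subset U'\},\qquad \dim U=Q-q,\quad \dim U'=Q+p.$$
It is the Schubert variety $\Omega_\lambda$ of the $p\times q$ rectangle, where we index so that $\dim_{\mathbb R}\Omega_\lambda=d|\lambda|$. Cycles are rectifiable currents, and volume means mass.

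**Previous results.** Complex Schubert varieties minimize volume over ℤ by Wirtinger's inequality [F1], but that argument gives nothing mod 2. Fomenko [Fo] and Berger [Be] treated projective subspaces of projective spaces.

Suppose that **$p=P$ or $q=Q$**. Calibrations then give minimality in oriented real Grassmannians under a parity condition (Gluck–Morgan–Ziller [GMZ]) and in quaternionic Grassmannians (Tasaki [T]). Under the same hypothesis, the main theorems of Lê [L, Theorems 3.1–3.3] give minimality mod 2 over all three fields. Lê conjectured [L, §4] that the hypothesis can be dropped.

Other work treats four-dimensional classes in real Grassmannians [GMM, Gu] and in $G_{2,2}(\mathbb C)$ [M]. The recent papers [Liu, CJZ] treat related Euclidean cones. I know of no earlier result on Lê's conjecture with $2\le p<P$ and $2\le q<Q$.

**New results.** For $a\in\mathbb Z_m$, let $|a|$ be the least absolute value of a representative.

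**Theorem A.** *Let 𝔽 = ℍ, with coefficients in ℤ or $\mathbb Z_m$. Every cycle in $G_{P,Q}$ in the class $\sum_{|\lambda|=n}a_\lambda[\Omega_\lambda]$ has volume at least*
$$\sum_{|\lambda|=n}|a_\lambda|\operatorname{vol}(\Omega_\lambda).$$
*Thus $\sum a_\lambda\Omega_\lambda$ minimizes volume in its class.*

The Schubert classes form a basis of homology, so this covers every class.

**Theorem B.** *There is an absolute constant $s_0$ with the following property. Assume, without loss of generality, that $p\ge q$. Suppose that one of the following holds:*

1. *𝔽 = ℍ;*
2. *𝔽 = ℝ or ℂ, and $p\ge 4q+5$;*
3. *𝔽 = ℝ or ℂ, and $p\ge q+s_0$.*

*Then, for all $P\ge p$ and $Q\ge q$, the submanifold $G_{p,q}\subset G_{P,Q}$ minimizes volume in its $\mathbb Z_2$-homology class. Over ℂ and ℍ the same holds for ℤ and every $\mathbb Z_m$.*

*If $dq\ge3$, every minimizer in the class is a sub-Grassmannian. This holds for coefficients in $\mathbb Z_2$, and over ℂ and ℍ also for ℤ.*

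I have not computed $s_0$. The remaining real and complex cases, all with $p-q<s_0$, are not settled here.

**Method.** As in [L], a Crofton formula reduces the problem to an inequality for tangent planes. We study a plane that maximizes the Crofton density. Over ℍ, a trace computation in the spirit of Lawson and Simons [LS] gives a maximum principle. Over ℝ and ℂ that trace can have the wrong sign. There we combine an equation of Hua type with a random hyperplane projection.

## 2. Crofton densities

Identify tangent spaces with $\mathbb F^{P\times Q}$, with inner product $\langle X,Y\rangle=\operatorname{Re}\operatorname{tr}X^*Y$. The group $\mathcal G=GL_P(\mathbb F)\times GL_Q(\mathbb F)$ acts by $X\mapsto g_1Xg_2^*$. Its maximal compact subgroup $K$ is the isotropy group.

Fix $n$ and put $N=dn$. A *plane* $V$ is a real $N$-dimensional subspace, identified up to sign with its unit $N$-vector. Thus $|gV|$ is the Jacobian of $g$ on $V$.

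For $|\lambda|=n$, let $W_\lambda$ be the plane of matrices supported on the Young diagram $\lambda$. Pairs of upper triangular matrices preserve it. By Gram–Schmidt, its $\mathcal G$-orbit among planes therefore equals its $K$-orbit $\mathcal O_\lambda$. For an $N$-vector $\xi$ define
$$F_\lambda(\xi)=\frac{\mathbb E_{W\in\mathcal O_\lambda}|\langle \xi,W\rangle|}{\mathbb E_{W\in\mathcal O_\lambda}|\langle W_\lambda,W\rangle|},$$
using the $K$-invariant probability measure. Up to scale, this is the support function of a Schubert zonoid [BBLM].

**Lemma 1.** *Let $\Sigma$ be a cycle in the class $\sum a_\mu[\Omega_\mu]$, with coefficients in $\mathbb Z_2$ if 𝔽 = ℝ, and in ℤ or $\mathbb Z_m$ otherwise. Then*
$$\int F_\lambda(T_x\Sigma)\,d\|\Sigma\|(x)\ \ge\ |a_\lambda|\operatorname{vol}(\Omega_\lambda).$$

*Proof.* The open cell of $\Omega_\lambda$ and the opposite cell $\Omega^\lambda$ meet at a coordinate point. Their tangent spaces there are $W_\lambda$ and $W_\lambda^\perp$. Each cell is an orbit of a subgroup of $GL_{P+Q}(\mathbb F)$, and the differentials of this group act through $\mathcal G$. So all tangent spaces of the first cell, and all normal spaces of the second, lie in $\mathcal O_\lambda$.

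The Poincaré formula of integral geometry [Br, H] now says that the integral in the lemma is a fixed constant times the mean of $\#(\Sigma\cap u\Omega^\lambda)$. Here $u$ runs over the unitary group of $\mathbb F^{P+Q}$, and points are counted with multiplicity.

For $\Sigma=\Omega_\lambda$ this count is almost surely 1, so the constant is $\operatorname{vol}(\Omega_\lambda)$. In general, almost every intersection is a 0-cycle representing the homological intersection number $\pm a_\lambda$. This follows from transversality for smooth chains and from slicing for currents [Br; F1, §4.3]. Hence the count is at least $|a_\lambda|$. ∎

For $W\in\mathcal O_\lambda$, the $N$-vector $g^*W$ is a multiple of an element of $\mathcal O_\lambda$. Averaging $|\langle gkV,W\rangle|=|\langle kV,g^*W\rangle|$ gives the mean value identity
$$\mathbb E_{k\in K}F_\lambda(k^{-1}gkV)=F_\lambda(V)\;\mathbb E_{W\in\mathcal O_\lambda}|g^*W|.\tag{1}$$
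By continuity it also holds for singular $g$. The function $g\mapsto F_\lambda(gV)$ is smooth on $\mathcal G$, because the substitution $W'=g^*W/|g^*W|$ moves all dependence on $g$ into a smooth kernel.

For a real orthonormal basis $X_1,\dots,X_N$ of $V$, put
$$R=\frac1d\sum_\sigma X_\sigma X_\sigma^*,\qquad C=\frac1d\sum_\sigma X_\sigma^*X_\sigma,\qquad T=\sum_{\sigma,\tau}(X_\sigma^*X_\tau)^2.$$
These matrices are Hermitian, $R,C\succeq0$, and $\operatorname{tr}R=\operatorname{tr}C=n$.

## 3. The quaternionic inequality

**Proposition 2.** *If 𝔽 = ℍ, every plane satisfies $\sum_{|\lambda|=n}F_\lambda(V)\le1$.*

Summing Lemma 1 over $\lambda$ then proves Theorem A.

*Proof.* Put
$$\mathcal Lf(V)=\sum_Z\frac{d^2}{dt^2}\Big|_{t=0}f(e^{tZ}V).$$
Here $Z$ runs over an orthonormal basis of the Hermitian $P\times P$ matrices acting on the left, together with one of the Hermitian $Q\times Q$ matrices acting on the right. On $K$-invariant functions along an orbit, $\mathcal L$ is the Laplacian of the connected symmetric space $K\backslash\mathcal G$.

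Expanding the Gram determinant gives
$$\frac{d^2}{dt^2}\Big|_{0}|e^{tZ}V|=\Big(\sum_\sigma\langle ZX_\sigma,X_\sigma\rangle\Big)^2+2\sum_\sigma|ZX_\sigma|^2-2\sum_{\sigma,\tau}\langle ZX_\sigma,X_\tau\rangle^2.$$
For either basis, $\sum Z^2$ is scalar and $2\sum_Z\langle Z,Y\rangle^2=|Y|^2+\operatorname{Re}\operatorname{tr}Y^2$. So the left basis contributes
$$\text{const}+d^2\operatorname{tr}R^2-d^2\operatorname{tr}C^2-\operatorname{tr}T.$$
The right basis contributes the analogous expression with $R$ and $C$ exchanged. Hence
$$\mathcal L|V|=\text{const}-2\operatorname{tr}T,\tag{2}$$
with a constant independent of $V$.

Let $\hat X$ be the complex $2P\times2Q$ matrix representing $X$, so that $\operatorname{tr}\hat X^*\hat Y=2\langle X,Y\rangle$. Put $S_{ij,kl}=\sum_\sigma(\hat X_\sigma)_{ij}(\hat X_\sigma)_{kl}$. Then
$$\sum|S_{ij,kl}|^2=\sum_{\sigma,\tau}(\operatorname{tr}\hat X_\sigma^*\hat X_\tau)^2=4N,\qquad 2\operatorname{tr}T=\sum\overline{S_{ij,kl}}\,S_{kj,il}.$$
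By Cauchy–Schwarz, $\operatorname{tr}T\ge-2N$.

For $W_\lambda$, use the basis of matrix units times $\epsilon\in\{1,i,j,k\}$. Only pairs in the same box contribute to $\operatorname{tr}T$, and each box contributes $\sum_{\epsilon,\epsilon'}\operatorname{Re}(\bar\epsilon\epsilon')^2=-8$. So $\operatorname{tr}T=-2N$ for every $\lambda$.

By (1) and (2), there is therefore a single constant $\gamma$ such that
$$\mathcal LF_\lambda=\gamma F_\lambda\ \text{ for all }\lambda,\qquad \mathcal L|\cdot|\le\gamma|\cdot|.$$
Let $V$ maximize $\sum F_\lambda$, with maximum $m\ge1$. The function
$$f(g)=m|gV|-\sum_\lambda F_\lambda(gV)$$
is nonnegative, vanishes at the identity, and satisfies $\mathcal Lf\le\gamma f$. By the strong maximum principle, $f\equiv0$.

Choose $\lambda$ with $F_\lambda(V)>0$, and rotate $V$ so that $\langle V,W_\lambda\rangle\ne0$. Let $g_t\in\mathcal G$ multiply the entry $(i,j)$ by $e^{t(\lambda_i-j+1/2)}$. For $t>0$ the exponent is positive exactly on $\lambda$ and negative elsewhere. Hence $g_tV/|g_tV|\to\pm W_\lambda$ as $t\to\infty$, and $m=\sum_\mu F_\mu(W_\lambda)$.

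Finally, let $\mu\ne\lambda$, and choose a box $(i,j)\in\lambda\setminus\mu$. Given $k=(k_1,k_2)\in K$, choose nonzero vectors

- $x\in\mathbb F^i$ orthogonal to $k_1\mathbb F^{i-1}$,
- $y\in\mathbb F^j$ orthogonal to $k_2\mathbb F^{j-1}$.

Then $xy^*$ lies in $W_\lambda$ and is orthogonal to $kW_\mu$. So $F_\mu(W_\lambda)=0$, and $m=1$. ∎

## 4. Rectangles and hyperplane projections

From now on $\lambda$ is the $p\times q$ rectangle. Write
$$F=F_\lambda,\qquad n=pq,\qquad s=p-q,\qquad \delta=d/2.$$
Call the elements of $\mathcal O_\lambda$ *product planes*. A *maximizer* is a plane maximizing $F$. Our goal is the following.

**Proposition 3.** *Under the hypotheses of Theorem B, $F\le1$ on all planes. If $dq\ge3$, equality holds only on product planes.*

Let $B_1,B_2$ be independent standard Gaussian matrices of sizes $P\times p$ and $Q\times q$. Polar decomposition gives
$$F(V)=c_{p,q}\,\mathbb E\,\big|\det{}_{\mathbb R}\big(V\to\mathbb F^{p\times q},\ X\mapsto B_1^*XB_2\big)\big|,\tag{3}$$
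with $c_{p,q}$ independent of $P,Q$. So adding zero rows or columns does not change $F$. Also, a maximizer has $\operatorname{rank}R\ge p$ and $\operatorname{rank}C\ge q$.

Let $V$ be a maximizer, and let $L\ge\operatorname{rank}C$ with $L>q$. After a rotation and adding or deleting zero columns, $V\subset\mathbb F^{P\times L}$. For a unit vector $v\in\mathbb F^L$ put
$$J_v=|V(I-vv^*)|=\det{}_{\mathbb R}(I-D_v)^{1/2},\qquad D_v=\sum_\sigma X_\sigma v\,\langle X_\sigma v,\cdot\rangle .$$
The real operator $D_v$ on $\mathbb F^P$ satisfies $0\preceq D_v\preceq I$ and has trace $d\,v^*Cv$.

Projection does not increase the rank of $C$, so the projected plane can be rotated back into $\mathbb F^{P\times Q}$. Maximality gives $F(V(I-vv^*))\le F(V)J_v$. For a product plane, $J_v=(1-\beta)^{\delta p}$, where $\beta$ has the Beta$(\delta q,\delta(L-q))$ distribution. Thus (1) gives
$$\mathbb E_vJ_v\ \ge\ \alpha_L:=\mathbb E(1-\beta)^{\delta p}=\frac{\Gamma(\delta(L-q+p))\,\Gamma(\delta L)}{\Gamma(\delta(L-q))\,\Gamma(\delta(L+p))}.\tag{4}$$
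The same argument applies to rows.

**Lemma 4.** *Let $V$ be a maximizer.*

(a) *If $dq\ge3$ and $\dim_{\mathbb R}u^*V\le dq$ for all $u\in\mathbb F^P$, then $\operatorname{rank}R=p$.*

(b) *If $\operatorname{rank}C=q$, then $F(V)=1$. If also $dq\ge3$, then $V$ is a product plane.*

*Proof.* In both cases $\dim_{\mathbb R}u^*V\le dq$ for all $u$. Suppose $\operatorname{rank}R>p$, and use the row version of (4) on the range of $R$.

The row operator $D_u$ has rank at most $dq$. Hence $R\preceq qI$, and the arithmetic–geometric mean inequality gives
$$J_u\le(1-u^*Ru/q)^{dq/2},$$
with equality for product planes. The matrix $R/q$ has trace $p$, so it is a nontrivial convex combination of projections of rank $p$.

If $dq\ge3$, strict convexity contradicts the row version of (4). This proves (a), and also (b) in this case.

If $dq=2$, equality must hold in the row version of (4). Some projection of $V$ is then a maximizer with smaller $\operatorname{rank}R$. Repeating, we reach a product plane, so $F(V)=1$. If $dq=1$, every plane with $\operatorname{rank}C=1$ is a product plane. ∎

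*Proof of Proposition 3 over ℍ.* The bound follows from Proposition 2. If $F(V)=1$, the maximum principle of §3, applied to $F$ alone, gives $F(gV)=|gV|$ for all $g$.

Let $g=I+(t-1)uu^*$ act on the left, with $|u|=1$ and $t\to\infty$. Then $F(gV)=O(t^{dq})$, because $|gW|\le t^{dq}$ for product planes $W$. On the other hand, $|gV|$ has order $t^{\dim_{\mathbb R}u^*V}$. Lemma 4(a) gives $\operatorname{rank}R=p$. Symmetrically, $\operatorname{rank}C=q$, so $V$ is a product plane. ∎

## 5. The structure of a real or complex maximizer

In §§5–6, 𝔽 is ℝ or ℂ and $V$ is a maximizer. Let $c_1,\dots,c_\ell$ be the nonzero eigenvalues of $C$. By Lemma 4(b), it remains to prove that $\ell=q$.

Writing $\|\cdot\|_1$ for the trace norm, put
$$M=\frac1d\sum_\sigma X_\sigma^*RX_\sigma,\qquad E=\frac{d(2-d)C-T}{d^2},\qquad \eta=\|E\|_1.$$
We have $\operatorname{tr}M=\operatorname{tr}R^2$. Also $0\preceq M\preceq nI$, since $d\,v^*Mv=\operatorname{tr}_{\mathbb R}(RD_v)$.

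**Lemma 5.** $H:=C^2-sC-M+E\succeq0$.

*Proof.* Fix a unit vector $e\in\mathbb F^Q$. Apply (3) to $V(I+ez^*)^{-1}$, for small $z\in\mathbb F^Q$. Change variables in $B_2$, and integrate over all $B_2$ with a given range. This writes $F(V(I+ez^*)^{-1})$ as an integral over rank-$q$ projections $\pi$, against a measure independent of $z$, of the kernel
$$k(z)=|1+z^*e|^{dq}\Big(|1+e^*\pi z|^2+(1-\beta)|\pi z|^2\Big)^{-d(p+Q)/2},\qquad\beta=e^*\pi e.$$
The expression in parentheses is the determinant of the compression of $(I+ez^*)^*(I+ez^*)$ to the range of $\pi$.

Let $\Delta$ be the Euclidean Laplacian in $z$. Differentiation at $0$ gives
$$\partial_ek=dq-d(p+Q)\beta,\qquad \Delta k=-\big(d(Q+s)+2-d\big)\partial_ek.$$
Inverting $I+ez^*$ corresponds to the map $z\mapsto-z/(1+e^*z)$. At $0$ this map has derivative $-I$ and Laplacian $2(2-d)e$. So $f(z)=F(V(I+ez^*))$ satisfies
$$\Delta f(0)=\big(d(Q+s)+d-2\big)\partial_ef(0).\tag{5}$$

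Let $f_0(z)=|V(I+ez^*)|$ and $Y_{\sigma\tau}=\langle X_\tau^*X_\sigma e,z\rangle$. To second order,
$$\log f_0=\operatorname{tr}Y+\tfrac d2|z|^2e^*Ce-\tfrac12\big(|Y|^2+\operatorname{tr}Y^2\big).$$
Therefore
$$\partial_ef_0(0)=d\,e^*Ce,\qquad \Delta f_0(0)=e^*\big(d^2C^2+d^2QC-d^2M-T\big)e.$$
The function $F(V)f_0-f$ has a minimum at $0$. Its gradient vanishes there and its Laplacian is nonnegative. Together with (5), this says that $e^*He\ge0$. ∎

**Lemma 6.** *We have $c_j\ge s-2/d$ for all $j$, and $\eta\le2n$. Moreover,*
$$\|M-C(C-s)\|_1\le3\eta,\qquad \sum_j(c_j-p)_+(c_j+q)\le3\eta,\tag{6}$$
$$\eta\le2d\Big(n-\frac{2\operatorname{tr}MC}{n}+\frac{\operatorname{tr}R^2\,\operatorname{tr}C^2}{n^2}\Big).\tag{7}$$

*Proof.* Put $S_{ij,kl}=\sum_\sigma(X_\sigma)_{ij}(X_\sigma)_{kl}$. For $t_\sigma\in\mathbb F$ we have $|\sum t_\sigma X_\sigma|^2\le d\sum|t_\sigma|^2$. So, in any orthonormal basis,
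$$|T_{jj}|=\Big|\sum_{i,k,l}\overline{S_{ij,kl}}S_{kj,il}\Big|\le\sum_{i,k,l}|S_{ij,kl}|^2\le d^2C_{jj}.$$
Hence $-C\preceq E\preceq\frac2dC$. This gives $\eta\le2n$ and, by Lemma 5, $c_j\ge s-2/d$.

Lemma 5 did not use $p\ge q$, so it also applies to rows. The trace of the row inequality is
$$\operatorname{tr}R^2+sn-\operatorname{tr}C^2+\operatorname{tr}E\ge0.$$
This says $\operatorname{tr}H\le2\operatorname{tr}E$. Since $M-C(C-s)=E-H$, the first part of (6) follows. The second follows from $M\preceq nI$ and the identity $c(c-s)-n=(c-p)(c+q)$.

Let $\Pi$ be the orthogonal projection onto $V$, and let $\Pi_0X=RXC/n$. The right side of (7) equals $2\|\Pi-\Pi_0\|^2$, in the real Hilbert–Schmidt norm. Work in a basis diagonalizing $E$.

Over ℝ, $S$ is the matrix of $\Pi$, and $E_{jj}=\frac12\sum_{i,k,l}(S_{ij,kl}-S_{kj,il})^2$. The matrix of $\Pi_0$ is invariant under $i\leftrightarrow k$, so (7) follows.

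Over ℂ, $\eta\le\frac14|S|^2$. The antilinear part of $\Pi$ is $X\mapsto\frac12S\bar X$, whose squared norm is $\frac12|S|^2$. Since $\Pi_0$ is complex linear, (7) follows again. ∎

## 6. Proof that ℓ = q

Suppose that $h_0:=\ell-q\ge1$. We derive a contradiction from (4).

### 6.1. The range p ≥ 4q + 5

Take $L=\ell$. By Lemma 6, $J_v\le e^{-\delta v^*Cv}\le e^{-\delta(s-2)}$. Since $\alpha_\ell\ge\alpha_{q+1}$, (4) gives $e^{s-2}\le\alpha_{q+1}^{-1/\delta}$.

Over ℂ, the right side is $\binom{p+q}q$. Over ℝ it is $\prod_{i=1}^q\gamma_i^2$, where
$$\gamma_i=\frac{\Gamma(\frac{p+i+1}2)\Gamma(\frac i2)}{\Gamma(\frac{p+i}2)\Gamma(\frac{i+1}2)}\ge1,\qquad\gamma_i\gamma_{i+1}=\frac{p+i}i.$$
In both cases,
$$e^{p-q-2}\le(p+1)\binom{p+q}q\le(p+1)(5/4)^p5^q.$$
The logarithm of the left side minus that of the right side increases with $p$. At $p=4q+5$ it exceeds $0.49q+1.88-\log(4q+6)$, which is positive for all $q\ge1$. This is a contradiction.

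### 6.2. A sharper projection estimate

Now let $p\le4q+4$, and let $s$ be large. Then $q\le p\le8q$ and $p\ge s$. By (6), $c_j=O(p)$. **All implied constants below are absolute.**

For an integer $h\ge h_0$, put $L=q+h$, $a=1/(p+h)$ and $\omega=h(1+aq)$. Define
$$\varphi(r)=a-\frac{\log(1+ar)}r,\qquad \Lambda(c)=\varphi(c-s)-\frac1c\log\Big(1+\frac{c(1+a(c-s))}\omega\Big),$$
$$\mathcal D=\sum_jc_j\big(\Lambda(c_j)-\Lambda(p)\big).$$
Since $\varphi(r)=\int_0^a\frac{tr}{1+tr}\,dt$, the function $\varphi$ is concave on $r\ge-2$, and $\varphi'=O(a^2)$ there.

**Lemma 7.** (a) $\mathcal D\ge-O(n/h^2)$. (b) *If $h\ge3h_0$, then* $\mathcal D\ge-O(1+\eta/p)$.

*Proof.* Put $A=C+aM$. Apply $\log\det Y\le\operatorname{tr}(Y-I)$ to the real operator $Y=(I+aR)^{1/2}(I-D_v)(I+aR)^{1/2}$. This gives
$$J_v\le\exp\big(\delta\operatorname{tr}R\varphi(R)-\delta v^*Av\big).\tag{8}$$

Diagonalize $R$ and $C$, and let $r_i$ be the eigenvalues of $R$. The weights $w_{ij}=\frac1d\sum_\sigma|(X_\sigma)_{ij}|^2$ have row sums $r_i$ and column sums $c_j$, and $\sum_iw_{ij}r_i=M_{jj}$. Jensen's inequality and (6) give
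$$\operatorname{tr}R\varphi(R)\le\sum_jc_j\varphi(M_{jj}/c_j)\le\sum_jc_j\varphi(c_j-s)+O(a^2\eta).$$
On positive semidefinite matrices, $\log\det(I+A/\omega)$ is $1/\omega$-Lipschitz in the trace norm. Using (6) to replace $A$ by $C+aC(C-s)\succeq0$, we obtain
$$\operatorname{tr}R\varphi(R)-\log\det(I+A/\omega)\le n\Lambda(p)+\mathcal D+O(a\eta/h).\tag{9}$$

Next we claim that
$$\mathbb E_ve^{-\delta v^*Av}\le\Xi\,\Big(\frac{e^{\omega-L}L^L}{\det(\omega+A)}\Big)^{\delta},\tag{10}$$
where one may always take $\Xi=1$, and may take $\Xi=O(\sqrt{h/L})$ if $h\ge3h_0$.

The first choice follows from $e^{-y}\le e^{-L}L^Ly^{-L}$ and the identity $\mathbb E_v(v^*Yv)^{-\delta L}=(\det Y)^{-\delta}$ for $Y\succ0$.

For the second, let $x\in\mathbb F^L$ have Gaussian density proportional to $e^{-\delta x^*(\omega+A)x}$, and let $\rho$ be the density of $|x|^2$. Polar coordinates give
$$\mathbb E_ve^{-\delta v^*Av}=e^{\delta\omega}\,\Gamma(\delta L)\,\delta^{-\delta L}\det(\omega+A)^{-\delta}\rho(1).$$
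The matrix $A$ vanishes on $\ker C$, which has dimension $h-h_0\ge2h/3\ge2$. Thus $|x|^2$ has an independent Gamma summand of shape $\delta(h-h_0)\ge1$ and rate $\delta\omega\le2h$. The density of that summand is $O(\sqrt h)$, so $\rho(1)=O(\sqrt h)$. Stirling's formula completes the proof of (10).

Put $\mathcal I=\int_0^p\int_0^q(h+x+y)^{-1}\,dx\,dy$. We have $\omega-L=-an$ and
$$n\Lambda(p)=an-p\log(1+aq)-q\log(1+p/h).$$
Evaluating the integral $\mathcal I$ gives the identity
$$n\Lambda(p)+\omega-L+L\log(L/\omega)=-\mathcal I.$$
Combining this with (4) and (8)–(10) yields
$$\log\alpha_L\le\log\Xi+\delta(\mathcal D-\mathcal I)+O(a\eta/h).\tag{11}$$

On the other hand,
$$\log\alpha_L=-\delta^2\int_0^p\!\!\int_0^q(\log\Gamma)''\big(\delta(h+x+y)\big)\,dx\,dy,$$
and $(\log\Gamma)''(z)=z^{-1}+\frac12z^{-2}+O(z^{-3})$ for $z\ge\frac12$. The integral of $(h+x+y)^{-2}$ over the rectangle is at most $\min\{n/h^2,\log(L/h)\}$. The integral of $(h+x+y)^{-3}$ is at most $\min\{n/h^2,1\}$. Hence
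$$\log\alpha_L\ge-\delta\mathcal I-O(n/h^2),\qquad \log\alpha_L\ge-\delta\mathcal I-\tfrac12\log(L/h)-O(1).$$
Insert these in (11), with the two respective choices of $\Xi$. Since $\eta\le2n$, we obtain (a) and (b). ∎

### 6.3. The maximizer is close to a product

Put
$$\kappa=\frac1p\sum_jc_j|p-c_j|.$$
Since $c_j\ge s-2$,
$$h_0=\sum_j(1-c_j/p)\le\frac{\kappa}{s-2}.\tag{12}$$

We have $a\omega=(1-ap)(1+aq)$. So $\Lambda(c)/a$ is a fixed analytic function of $(ac,ap,aq)$ near the origin. Its Taylor expansion gives
$$\Lambda(c)=-a-\frac{a^2s}2+a^3\Big(\frac{c(c-s)}3-\frac{s^2}3-n\Big)+\cdots .$$
For $c=O(p)$ and small $ap$, the derivative of the remainder in $c$ is $O(a^4p^2)$. Therefore
$$\Lambda(c)-\Lambda(p)=(c-p)\Big[\frac{a^3(c+q)}3+O(a^4p^2)\Big].$$

Take $h=\max\{h_0,K_0p\}$, where $K_0$ is a sufficiently large absolute integer. At each $c=c_j$, the bracket then lies between $a^3q/6$ and $O(a^3p)$. By (6), $\sum_jc_j(c_j-p)_+=O(n)$. Hence
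$$\mathcal D\le-\tfrac16a^3n\kappa+O(a^3pn).$$
Lemma 7(a) now gives $\kappa=O(h)=O(h_0+p)$. For large $s$, (12) lets us absorb the $h_0$ term, so
$$\kappa=O(p),\qquad h_0=O(p/s).\tag{13}$$

From (13), (6) and $\eta\le2n$ we get
$$\operatorname{tr}C^2=pn+O(n),\qquad \operatorname{tr}R^2=\operatorname{tr}M=qn+O(n),\qquad \operatorname{tr}MC=n^2+O(pn).$$
Substituting these in (7), and then using (6) again, gives
$$\eta=O(p),\qquad\sum_j(c_j-p)_+=O(1).\tag{14}$$

### 6.4. The contradiction

Now take $h=3h_0$. By (13), $p/h\to\infty$ as $s\to\infty$, uniformly in all other data. Also
$$\sum_jc_j\big(\varphi(c_j-s)-\varphi(q)\big)=O(a^2p\kappa)=O(1).$$
So Lemma 7(b) and (14) give
$$\sum_j\log\Big(1+\frac{\theta_jc_j}h\Big)\le q\log\Big(1+\frac ph\Big)+O(1),\qquad\theta_j=\frac{h+q+c_j}{h+q+p}\ge\frac19.$$

Call $c_j$ *large* if $c_j\ge p/2$, and *small* otherwise. Let the number of large eigenvalues be $q-t$, so that there are $h_0+t$ small ones. The term of a large eigenvalue differs from $\log(1+p/h)$ by $O(|c_j-p|/p)$. These errors sum to $O(\kappa/p)=O(1)$. Thus
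$$\sum_{c_j\text{ small}}\log\Big(1+\frac{c_j}{9h}\Big)-t\log\Big(1+\frac ph\Big)\le O(1).\tag{15}$$

We bound the left side from below in three cases.

- If $t<0$, it is at least $\log(1+p/h)$.
- If $t=0$, it is at least
$$h_0\log\Big(1+\frac{s-2}{27h_0}\Big)\ge\log\Big(1+\frac{s-2}{27}\Big).$$
- If $t\ge1$, then by (14) the small eigenvalues sum to at least $tp-O(1)\ge\frac34tp$. By concavity of $\log(1+c/(9h))$ on $[0,p/2]$, the left side is at least
$$t\Big[\tfrac32\log\Big(1+\frac p{18h}\Big)-\log\Big(1+\frac ph\Big)\Big].$$

Each lower bound tends to infinity uniformly as $s\to\infty$. This contradicts (15) once $s\ge s_0$, for an absolute constant $s_0$. Hence $\ell=q$, and Lemma 4(b) completes the proof of Proposition 3. ∎

## 7. Proof of Theorem B

Minimality follows from Lemma 1 and Proposition 3.

For uniqueness, let $dq\ge3$, and let $\Sigma$ be a minimizer with coefficients in $\mathbb Z_2$ or ℤ as in the theorem. Its support is a smooth submanifold outside a closed set $\mathrm{Sing}$ of Hausdorff dimension at most $N-2$. This is due to Federer [F2] for $\mathbb Z_2$ and to Almgren [A] for ℤ. By Lemma 1 and Proposition 3, all tangent planes of the regular part are product planes. We use a local rigidity argument of the kind found in [GMZ, Bry].

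In a standard affine chart $\mathbb F^{P\times Q}$, the tangent planes are still product planes, because the differentials of the chart act through $\mathcal G$. At a point with tangent plane $\mathbb F^{p\times q}$, the Euclidean second fundamental form is therefore
$$\mathrm{II}(X,Y)=A_1(X)Y+YA_2(X).$$
Here $A_1,A_2$ are real linear, and the two terms lie in the lower-left and upper-right blocks. Each term is thus symmetric in $X$ and $Y$.

Put $b(X,Y)=A_1(X)Y$. For $x,y\in\mathbb F^{q\times q}$, symmetry gives
$$b(X,Y)xy=b(Xx,Yy)=b(X,Y)yx.$$
The matrices annihilating all values of $b$ on the right form a two-sided ideal, and it contains all commutators. The algebra $\mathbb F^{q\times q}$ is simple and noncommutative, so $b=0$. The second term vanishes in the same way.

Thus the regular part is locally an affine product plane, that is, an open piece of a sub-Grassmannian. By analyticity, a connected component of the regular part lies in a single sub-Grassmannian $G'$. It is open and closed in $G'\setminus\mathrm{Sing}$, which is connected. So $\Sigma$ contains $G'$. Their volumes are equal, and hence $\Sigma=G'$. ∎

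## 8. Remarks

**Limits of the pointwise inequalities.** Proposition 2 fails over ℂ. For $V=\mathbb H\subset\mathbb C^{2\times2}$, both two-box diagrams give $F_\lambda(V)=3/4$; compare [M]. Proposition 3 needs some restriction over ℝ. For $p=q=1$, the line spanned by $I_2$ has $F=\pi/(2\sqrt2)>1$.

**The Cayley plane.** Lê also conjectured [L, §4] that a Crofton bound is attained in every class of $H_8(\mathbb OP^2;\mathbb Z)$. This has a short proof using the family of all projective lines, any two of which meet in one point.

Their tangent and normal spaces are the $+1$-eigenspaces $L_u$ of the involutions $I_u=\sum u_iI_i$, where $u\in S^8$ and $I_1,\dots,I_9$ is the $\mathrm{Spin}(9)$ Clifford system on $\mathbb R^{16}$. For an 8-plane $V$ with projection $\Pi$, define $x$ by $\langle x,u\rangle=\frac18\operatorname{tr}\Pi I_u$. Then $|x|\le1$, and the arithmetic–geometric mean inequality gives
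$$|\langle V,L_u\rangle|\le\Big(\frac{1+\langle x,u\rangle}2\Big)^4.$$
The mean of the right side over $u$ increases with $|x|$. For $V=L_w$ we have $x=w$, and equality holds. So the Crofton bound is attained by every multiple of a projective line.

## References

[A] F. Almgren, *Almgren's Big Regularity Paper*, World Scientific, 2000.

[BBLM] P. Breiding, P. Bürgisser, A. Lerario, L. Mathis, Probabilistic intersection theory in Riemannian homogeneous spaces, arXiv:2502.08256.

[Be] M. Berger, Du côté de chez Pu, *Ann. Sci. École Norm. Sup.* 5 (1972), 1–44.

[Br] J. Brothers, Integral geometry in homogeneous spaces, *Trans. Amer. Math. Soc.* 124 (1966), 480–517.

[Bry] R. Bryant, Rigidity and quasi-rigidity of extremal cycles in Hermitian symmetric spaces, arXiv:math/0006186.

[CJZ] H. Cui, X. Jiao, H. Zhu, Real determinantal and Segre varieties: stability and area minimization, arXiv:2611.23980.

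[F1] H. Federer, *Geometric Measure Theory*, Springer, 1969.

[F2] H. Federer, The singular sets of area minimizing rectifiable currents with codimension one and of area minimizing flat chains modulo two with arbitrary codimension, *Bull. Amer. Math. Soc.* 76 (1970), 767–771.

[Fo] A. Fomenko, Minimal compacta in Riemannian manifolds and Reifenberg's conjecture, *Math. USSR Izv.* 6 (1972), 1037–1066.

[GMM] H. Gluck, D. Mackenzie, F. Morgan, Volume-minimizing cycles in Grassmann manifolds, *Duke Math. J.* 79 (1995), 335–404.

[GMZ] H. Gluck, F. Morgan, W. Ziller, Calibrated geometries in Grassmann manifolds, *Comment. Math. Helv.* 64 (1989), 256–268.

[Gu] W. Gu, The stable 4-dimensional geometry of the real Grassmann manifolds, *Duke Math. J.* 93 (1998), 155–178.

[H] R. Howard, The kinematic formula in Riemannian homogeneous spaces, *Mem. Amer. Math. Soc.* 106 (1993), no. 509.

[L] Lê Hông Vân, Application of integral geometry to minimal surfaces, *Internat. J. Math.* 4 (1993), 89–111; corrected version, arXiv:1401.5227.

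[Liu] Z. Liu, Area-minimizing submanifolds are not generically smooth, except for geodesics, minimal surfaces, and minimal hypersurfaces, arXiv:2607.24735.

[LS] H. B. Lawson, J. Simons, On stable currents and their application to global problems in real and complex geometry, *Ann. of Math.* 98 (1973), 427–450.

[M] F. Morgan, Least-volume representatives of homology classes in $G(2,\mathbb C^4)$, *Ann. Sci. École Norm. Sup.* 22 (1989), 127–135.

[T] H. Tasaki, Calibrated geometries in quaternionic Grassmannians, *Osaka J. Math.* 25 (1988), 591–597.
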